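\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\mathfrak d}
\newcommand{\del}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{assumption}[theo]{Assumption}
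\newtheorem*{theonn}{Theorem}

\title{Twisting as a Mechanism of Spatial Analyticity in Ideal Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The particle paths of an ideal fluid are analytic in time even when the velocity is only $C^{1,\alpha}$. We show that differential rotation, sustained for all time, forces analyticity in space.

For the two-dimensional Euler equations we prove that a regular closed level curve of the vorticity is real analytic, uniformly in time, if the velocity stays bounded in $C^8$ near the curve for all $t\in\R$ and the flow twists along it. We assume no periodicity, no smallness, no Diophantine condition, and nothing about the fluid away from the curve. In particular, in a periodic, quasi-periodic or almost periodic flow of this regularity, every regular level curve with nonzero mean shear is analytic. This establishes, for smooth twisting flows, the partial analyticity of the Euler attractor proposed by Khesin, Misio\l ek and Shnirelman.

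In three dimensions we prove that a regular Bernoulli torus of a $C^\infty$ steady flow is a real analytic surface whenever the winding number of the streamlines has nonzero derivative across it. Equivalently, the sheared pressure surfaces of a smooth magnetohydrostatic equilibrium are analytic. Without shear this is false.
\end{abstract}

\tableofcontents

\section{Introduction}

The particle trajectories of a $C^{1,\alpha}$ solution of the incompressible Euler equations
\begin{equation}\label{euler}
\del_tu+u\cdot\na u+\na p=0,\qquad \na\cdot u=0,
\end{equation}
are analytic functions of time \cite{serfati,gamblin,shnirelman,fz,cvw}. Hernandez \cite{hernandez} traced this to two properties of the ODE solved by the flow map: its right hand side is locally bounded on a Banach space, and it preserves analytic dependence on a parameter. He verified them for vortex patches and for the pressureless Euler--Poisson system, and he showed that analyticity fails for the compressible Euler and Vlasov--Poisson equations. It also fails for \eqref{euler} when the vorticity is merely bounded, by recent work of Latocca and Zodji \cite{lz}. Our purpose is to show that a mechanism of a similar kind creates analyticity in the \emph{space} variables.

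For a steady flow, time analyticity already says something about space, since the streamlines are analytic curves \cite{nadirashvili,ds}. In two dimensions these are the level curves of the vorticity $\om$. Khesin, Misio\l ek and Shnirelman \cite[Section 6]{kms} call this partial analyticity. They propose that the level curves of $\om$ are also analytic for the flows expected to describe the long time behavior of a two-dimensional fluid, namely those whose vorticity orbit is precompact in $L^2$. The first cases are time-periodic and quasi-periodic flows. There is a parallel question in three dimensions. By Arnold's theorem, the compact regular level surfaces of the Bernoulli function of a steady flow are invariant tori, and one may ask whether these tori are analytic.

Neither question is answered by the analyticity of trajectories. In each case we have a two-dimensional surface, in space-time or in space, which is ruled by analytic curves, and the issue is its regularity across those curves. No argument on a bounded time interval can apply, because the initial vorticity may have any smooth level curves. Analyticity in one Lagrangian label is known to propagate \cite{ckv}, but it has to be present in the data. To our knowledge, the earlier positive answers concern flows that are steady in a moving frame in two dimensions, and flows with a continuous symmetry in three.

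Our main result is the following. Let $\ga_t$ be a closed level curve of $\om$, carried by the fluid, on which $\na\om\ne0$. Let $\vp_{t,t'}$ be the flow map from time $t$ to time $t'$. \emph{If $u$ is bounded in $C^8$ on a material neighborhood of $\ga_t$ for all $t\in\R$, and
\begin{equation}\label{twist}
\sup_{T>0}\ \inf_{t\in\R}\ \max_{\ga_t}|\na\vp_{t,t+T}|=\infty,
\end{equation}
then the curves $\ga_t$ are real analytic, uniformly in $t$.} Condition \eqref{twist}, which we call twisting, asks that the deformation of the fluid along the curve become large, uniformly in the starting time. For a time-periodic curve and flow it says that the rotation number has nonzero derivative across the level curves. There is no arithmetic condition on the rotation number itself.

In Section 2 we give the general method. We slide the fluid labels a distance $s$ along the level sets, which is a symmetry of the Lagrangian equations, and we regard $s$ as the time variable of an ODE. The right hand side of this ODE loses one tangential derivative. We show that its solution is analytic provided that a single linear estimate recovers the derivative. The use of a symmetry parameter to prove analyticity goes back to Angenent \cite{angenent} and others; see \cite{eps} for localized translations and \cite{ce} for the streamlines of steady water waves. Those arguments rest on parabolic or elliptic estimates.

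In Section 3 we prove the linear estimate in two dimensions, where the equation is a transport equation. The model is $D=\del_t+I\del_\theta$, which moves the frequency $(j,\eta)$ dual to $(\theta,I)$ to $(j,\eta-jt)$. If $f$ stays regular in both directions of time, then $\del_\theta f$ is determined by $Df$, and is only one derivative less regular. The Biot--Savart law returns exactly this derivative. The underlying effect is the Orr mechanism of inviscid damping \cite{bm}, and the estimate is a relative of Hardy's inequality and of Melrose's radial point estimates \cite{melrose}. We obtain Theorem \ref{main2}, and apply it to almost periodic flows, to long time limits, and to flows near a steady state.

Theorem \ref{main2} can also be read as a criterion for the creation of small scales. A solution with one non-analytic regular level curve must either be unbounded in $C^8$ or fail to twist along that curve. Twisting has been used to prove growth of norms by Koch \cite{koch} and by Drivas, Elgindi and Jeong \cite{dej}. Alazard and Said \cite{as} proved growth for generic data. Shnirelman \cite{shn97} and Said \cite{said} showed that limited Sobolev regularity of the data forces growth of the flow map. The criterion here applies to individual $C^\infty$ data.

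In Section 4 we treat steady flows in three dimensions and prove that twisting Bernoulli tori are analytic (Theorem \ref{main3}). Vortex stretching now contributes a term of the same order as the one we gain. We absorb it by showing that the constant in the linear estimate tends to zero as the number of derivatives grows. Steady flows with nested tori and no continuous symmetry have recently been constructed \cite{glt,landreman}, including a twisting family in \cite{landreman}. Our theorem says that every smooth twisting example must have analytic tori.

In Section 5 we use two classical families of exact solutions to show what can happen without twisting. We do not settle the proposal of \cite{kms} in full. Our domains are flat, a bound in $C^8$ is stronger than precompactness of the vorticity, and we do not know whether \eqref{twist} can be dropped for smooth two-dimensional flows.

\section{A general ODE method for proving tangential analyticity}

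\subsection{The basic structure}

Let $B$, $B_-$ and $E$ be real Banach spaces, with $B$ continuously included in $B_-$. Let $\Phi:B\to E$ be a continuous polynomial, that is, a finite sum of bounded multilinear maps restricted to the diagonal. Let $s\mapsto W_s$ be a $C^1$ curve in $B$, defined near $s=0$, with $W_0=0$. The method has two criteria.

\begin{itemize}
\item \textbf{Symmetry.} There are $z\in B_-$ and a bounded linear map $Z:B\to B_-$ such that
\begin{equation}\label{crit1}
\Phi(W_s)=0,\qquad \frac{dW_s}{ds}=z+ZW_s .
\end{equation}
\item \textbf{Recovery of the lost derivative.} For all $V\in B$,
\begin{equation}\label{crit2}
\norm V_B\le C\big(\norm{\Phi'(0)V}_E+\norm V_{B_-}\big).
\end{equation}
\end{itemize}

\begin{theo}\label{abstract}
If \eqref{crit1} and \eqref{crit2} hold, then $W_s$ is a smooth curve in $B$ near $s=0$, and there is a constant $C$ such that $\norm{\del_s^kW_s|_{s=0}}_B\le C^kk!$ for all $k\ge1$.
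\end{theo}

\begin{proof}
Define $A(s):B\to E\times B_-$ by $A(s)V=(\Phi'(W_s)V,V)$, and put $P(s)=(0,z+ZW_s)$. With $V_s=dW_s/ds$, criterion \eqref{crit1} gives
\begin{equation}\label{overdet}
A(s)V_s=P(s).
\end{equation}
By \eqref{crit2} and continuity, $\norm V_B\le C\norm{A(s)V}$ for all $V$ and all small $s$.

The maps $A$ and $P$ are $C^1$, so the right hand side of
\[
A(s)\frac{V_{s+h}-V_s}h=\frac{P(s+h)-P(s)}h-\frac{A(s+h)-A(s)}hV_{s+h}
\]
converges as $h\to0$. The lower bound for $A(s)$ shows that the difference quotients of $V_s$ are Cauchy. Thus $V_s$ is differentiable and $AV'=P'-A'V$. The same lower bound shows that $V'$ is continuous. This equation again has the form \eqref{overdet}, so by induction $V$ is $C^k$ whenever $A$ and $P$ are. Hence $W\in C^k$ implies $W\in C^{k+1}$, and $W$ is smooth.

Let $\alpha_k=\norm{\del_s^kW_s|_{s=0}}_B/k!$, and consider the formal series $\alpha(s)=\sum_{k\ge1}\alpha_ks^k$. Write \eqref{overdet} as $A(0)V_s=P(s)-(A(s)-A(0))V_s$ and compare Taylor coefficients. For some constants $K$ and $n$ we find, coefficient by coefficient,
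\[
\alpha'\le K(1+\alpha)+K(\alpha+\dots+\alpha^n)\alpha' .
\]
The coefficient of $s^k$ is $(k+1)\alpha_{k+1}$ on the left. On the right it is a polynomial in $\alpha_1,\dots,\alpha_k$ with nonnegative coefficients. So $\alpha$ is majorized by the solution of
\[
y'=\frac{K(1+y)}{1-K(y+\dots+y^n)},\qquad y(0)=0,
\]
which is analytic at $0$.
\end{proof}

\subsection{The Euler equations as a polynomial system}

Let $d=2$ or $3$, and let $\T=\R/2\pi\mathbb Z$. We use labels $y=(\theta,I)\in\T^{d-1}\times[-\delta,\delta]$, with $\delta<1$. The indices $i,j,k,l,p$ refer to labels, the indices $a,b,c,e$ refer to Cartesian coordinates, and repeated indices are summed.

\begin{defn}\label{chart}
An adapted chart for a solution $u$ of \eqref{euler} is a family of embeddings $X(\cdot,t)$ of $\T^{d-1}\times[-\delta,\delta]$ into the fluid such that
\begin{equation}\label{adapted}
\det\na X=1,\qquad DX=u(X,t),\qquad\text{where } D=\del_t+v\cdot\na_y,\quad v=(\rho(I,t),0).
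\end{equation}
We also require that $\om(X,t)=w(I)$ if $d=2$, and that $\om(X,t)=\beta^j\del_jX$ with $\beta=(\beta^1(I),\beta^2(I),0)$ if $d=3$.
\end{defn}

Our charts will be at least $C^6$ in $y$, and continuous and piecewise $C^1$ in $t$. We take as independent unknowns the matrix $M=\na X$, with columns $M_j=\del_jX$, the Christoffel symbols $\Ga$, and the velocity gradient $L$:
\[
\del_i\del_jX=\Ga^k_{ij}M_k,\qquad L^a_b=(\del_bu^a)(X,t).
\]
Note that $\Ga^k_{ij}=\Ga^k_{ji}$ and $\Ga^k_{kj}=\del_j\log\det M=0$. Let $N$ be the adjugate matrix of $M$. It is a polynomial in $M$, and it equals $M^{-1}$ for an adapted chart. The operators $\dd_a=N^i_a\del_i$ then represent the Cartesian derivatives. We also write
\begin{align*}
(\cL_v\Ga)^k_{ij}&=v^p\del_p\Ga^k_{ij}+\del_iv^p\,\Ga^k_{pj}+\del_jv^p\,\Ga^k_{ip}-\del_pv^k\,\Ga^p_{ij},\qquad \cD=\del_t+\cL_v,\\
(\curl\Ga)^k_{lij}&=\del_l\Ga^k_{ij}-\del_i\Ga^k_{lj}.
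\end{align*}

\begin{lem}\label{system}
In an adapted chart,
\begin{align}
\del_iM_j&=\Ga^k_{ij}M_k,\label{E1}\\
(\curl\Ga)^k_{lij}&=\Ga^p_{lj}\Ga^k_{ip}-\Ga^p_{ij}\Ga^k_{lp},\label{E2}\\
\dd_c\dd_cL^a_b&=F^a_b,\label{E3}\\
(\cD\Ga)^k_{ij}+\del_i\del_jv^k&=\big(N(\del_iL)M_j\big)^k.\label{E4}
\end{align}
Here, with $\dd^\perp=(-\dd_2,\dd_1)$,
\begin{equation}\label{F}
F^a_b=\dd_b\dd^\perp_aw\quad(d=2),\qquad
F^a_b=-\epsilon_{ace}N^i_bN^j_cM^e_k\big((\cL_\beta\Ga)^k_{ij}+\del_i\del_j\beta^k\big)\quad(d=3).
\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{E1} defines $\Ga$, and \eqref{E2} expresses $\del_l\del_iM_j=\del_i\del_lM_j$. Differentiating $DX=u(X,t)$ gives $DM_j=LM_j-\del_jv^pM_p$. A second differentiation gives
\[
D(\Ga^k_{ij}M_k)+\big(\del_iv^p\,\Ga^k_{pj}+\del_jv^p\,\Ga^k_{ip}+\del_i\del_jv^k\big)M_k=(\del_iL)M_j+\Ga^k_{ij}LM_k .
\]
When we insert the formula for $DM_k$, the terms with undifferentiated $L$ cancel, and we obtain \eqref{E4}. For $d=3$ the same computation, starting from $\beta\cdot\na X=\om(X,t)$, gives
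\[
(\na^2\om)(X,t)(M_i,M_j)=\big((\cL_\beta\Ga)^k_{ij}+\del_i\del_j\beta^k\big)M_k .
\]
Equation \eqref{E3} is now the gradient of $\Delta u=\na^\perp\om$ if $d=2$, and of $\Delta u=-\curl\om$ if $d=3$.
\end{proof}

Fix an adapted chart. For a triple $V=(\dot M,\dot\Ga,\dot L)$ supported in $|I|\le\delta/2$, let $\Phi(V)=(\Phi_1,\dots,\Phi_4)$ consist of the left minus the right hand sides of \eqref{E1}--\eqref{E4}, evaluated at $(M+\dot M,\Ga+\dot\Ga,L+\dot L)$. The functions $v$, $w$ and $\beta$ are held fixed. Then $\Phi$ is a polynomial in $V$ and its derivatives, and $\Phi(V)$ is supported in $|I|\le\delta/2$. Its linearization has the form
\begin{equation}\label{lin}
\begin{aligned}
\Phi_1'(0)V&=\na\dot M+[\dot M,\dot\Ga],&
\Phi_3'(0)V&=\mathsf g^{ij}\del_i\del_j\dot L+[\na\dot L,\dot M,\na\dot M]+[\dot\Ga,\na_\theta\dot\Ga]_{d=3},\\
\Phi_2'(0)V&=\curl\dot\Ga+[\dot\Ga],&
\Phi_4'(0)V&=\cD\dot\Ga+[\na\dot L,\dot M].
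\end{aligned}
\end{equation}
Here $\mathsf g^{ij}=N^i_cN^j_c$ is positive definite. A bracket denotes a linear combination of the components listed, with coefficients determined by the chart. The bracket marked $d=3$ is absent in two dimensions.

Now choose $\chi\in C_c^\infty(-\delta/2,\delta/2)$ equal to $1$ for $|I|\le\delta/4$. Let $\zeta$ be $\chi(I)$ times one of the coordinate vectors in the $\theta$ directions, and set
\[
X_s(y,t)=X(y+s\zeta,t).
\]
The map $y\mapsto y+s\zeta$ preserves volume, preserves $I$, and commutes with $\na_\theta$. So $X_s$ is an adapted chart with the same $v$, $w$ and $\beta$. Let $M_s,\Ga_s,L_s$ be its unknowns, and let
\begin{equation}\label{Ws}
W_s=(M_s-M,\ \Ga_s-\Ga,\ L_s-L).
\end{equation}
Lemma \ref{system} gives $\Phi(W_s)=0$. From $\del_sX_s=\zeta\cdot\na X_s$, the computation in that lemma gives $\del_s\Ga_s=\cL_\zeta\Ga_s+\na^2\zeta$. Hence $\del_sW_s=z+ZW_s$, where $z=\del_sW_s|_{s=0}$ and
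\begin{equation}\label{Z}
ZV=\big(\zeta\cdot\na\dot M_j+\del_j\zeta^p\dot M_p,\ \ \cL_\zeta\dot\Ga,\ \ \zeta\cdot\na\dot L\big).
\end{equation}
The operator $Z$ differentiates only in $\theta$. Where $\chi=1$, derivatives in $s$ are derivatives in $\theta$. To prove analyticity in $\theta$, it therefore remains to choose spaces in which \eqref{crit2} holds.

\section{Analyticity of vorticity level curves in two dimensions}

Let $\Omega$ be an open subset of $\R^2$ or of a flat torus. Let $u$ solve \eqref{euler} in $\Omega$ for all $t\in\R$, and let $\om=\del_1u_2-\del_2u_1$. A \emph{regular level curve} is a simple closed curve on which $\om$ is constant and $\na\om\neq0$. We write $\vp_t=\vp_{0,t}$.

\begin{assumption}\label{bounded}
The curve $\ga_0$ is a regular level curve at time $0$, and it has a neighborhood $\cU_0$ whose particles remain in $\Omega$ for all time. On the set $\{(x,t):t\in\R,\ x\in\vp_t(\cU_0)\}$, the velocity and its spatial derivatives up to order $8$ are continuous and bounded.
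\end{assumption}

We put $\ga_t=\vp_t(\ga_0)$, and we say that the flow \emph{twists} along $\ga_t$ if \eqref{twist} holds. The goal of this section is Theorem \ref{main2}, whose content is as follows.

\begin{theonn}
If Assumption \ref{bounded} holds and the flow twists along $\ga_t$, then $\ga_t$ and all nearby level curves are real analytic, with bounds independent of $t$.
\end{theonn}

Constants in this section may depend on the solution, but never on time.

\subsection{The Lagrangian setting}

We first show that the level curves cannot degenerate, and we express the deformation along $\ga_t$ through one scalar function. With $\mathbf t$ a unit tangent and $d\ell$ arclength, define the \emph{shear} of $\ga_t$ by
\begin{equation}\label{shear}
S(t)=4\pi^2\Big(\oint_{\ga_t}\frac{d\ell}{|\na\om|}\Big)^{-3}\oint_{\ga_t}\mathbf t^\perp\cdot(\na u+\na u^T)\mathbf t\,\frac{d\ell}{|\na\om|^3}.
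\end{equation}

\begin{lem}\label{coords}
Under Assumption \ref{bounded} there are $\delta>0$, a $C^7$ function $w$ with $w'>0$, embeddings $X^t$ of $\T\times[-\delta,\delta]$, and $C^6$ functions $R_t(I)$ with $R_t(0)=0$, with the following properties.

(i) We have $\det\na X^t=1$, $\om(X^t,t)=w(I)$ and $X^t(\T\times\{0\})=\ga_t$. The derivatives of $X^t$ of orders $1$ to $6$ are bounded uniformly in $t$.

(ii) For all $t,t'$,
\begin{equation}\label{conj}
\vp_{t,t'}(X^t(\theta,I))=X^{t'}\big(\theta+R_{t'}(I)-R_t(I),I\big).
\end{equation}

(iii) The function $a(t)=R_t'(0)$ is continuous. At each point of $\ga_t$, $|\na\vp_{t,t'}|$ is comparable to $1+|a(t')-a(t)|$. Moreover $a(t')-a(t)=\int_t^{t'}S+O(1)$.
\end{lem}

\begin{proof}
Write $J\na\om=(\del_2\om,-\del_1\om)$. At time $0$, the level curves near $\ga_0$ are periodic orbits of this $C^6$ field. Their period $P$ is a $C^6$ function of the level. Define $w$ by $w'=2\pi/P(w)$, with $w(0)$ the value of $\om$ on $\ga_0$. Starting from a point of $\ga_0$, solve
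\begin{equation}\label{odes}
\del_IX(0,I)=w'(I)\frac{\na\om}{|\na\om|^2}(X(0,I)),\qquad \del_\theta X=\frac{J\na\om(X)}{w'(I)} .
\end{equation}
For small $\delta$ this gives a $C^6$ embedding $X^0$ of $\T\times[-2\delta,2\delta]$ into $\cU_0$, with $\om(X^0,0)=w(I)$ and $\det\na X^0=1$. Both identities persist for $Y(\theta,I,t)=\vp_t(X^0(\theta,I))$. Together they imply that $\mathbf e=\del_\theta Y$ equals $J\na\om(Y,t)/w'(I)$.

It follows that $|\mathbf e|\le C$ and $|\del_\theta\log|\mathbf e||\le C$. If $|I|\le\delta$, the curve $Y(\cdot,I,t)$ is either noncontractible in the torus, or it encloses one of the two parts into which it cuts the annulus. Each part has area at least $2\pi\delta$. In both cases the length $\int|\mathbf e|\,d\theta$ is bounded below. Hence $|\mathbf e|\ge c$ and $|\na\om(Y,t)|\ge c$ for $|I|\le\delta$ and all $t$.

Let $X^t$ solve \eqref{odes} at time $t$, starting from $Y(0,0,t)$. The right hand sides are uniformly bounded in $C^6$. Also $X^t(\theta,I)=Y(\theta-R_t(I),I,t)$ for a $C^6$ function $R_t$ vanishing at $0$, because both maps solve the same ODE in $\theta$. This proves (i) and (ii).

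Differentiate \eqref{conj} at $I=0$. Since $\na X^t$ and its inverse are bounded, we get the comparison in (iii). On $I=0$ put $\kappa=\del_IY\cdot\mathbf e/|\mathbf e|^2$. We have $\del_IY=\del_IX^t+a(t)\mathbf e$, and $\del_IX^t\perp\mathbf e$ at $\theta=0$. Thus $\kappa=a(t)+O(1)$, with equality $\kappa=a(t)$ at $\theta=0$, and so $a$ is continuous. Both $\mathbf e$ and $\del_IY=\kappa\mathbf e+\mathbf e^\perp/|\mathbf e|^2$ evolve by multiplication by $\na u$. Therefore
\[
\del_t\kappa=\mathbf e^\perp\cdot(\na u+\na u^T)\mathbf e\,/\,|\mathbf e|^4 .
\]
Since $d\theta=d\ell/|\mathbf e|$ and $P=\oint d\ell/|\na\om|$, the mean of this expression over $\theta$ is $S(t)$.
\end{proof}

\begin{lem}\label{goodchart}
Suppose in addition that the flow twists along $\ga_t$. After decreasing $\delta$, there is an adapted chart $X$ with $X(\T\times\{0\},t)=\ga_t$, whose derivatives in $y$ of orders $1$ to $6$ are bounded, and for which
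\begin{equation}\label{rho}
\sup_t\norm{\rho(\cdot,t)}_{C^6}<\infty,\qquad \pm\del_I\rho\ge c>0\quad\text{for }|I|\le\delta,\ t\in\R,
\end{equation}
with a fixed choice of sign.
\end{lem}

\begin{proof}
By \eqref{twist} and Lemma \ref{coords}, there is $T$ such that $|a(t+T)-a(t)|\ge1$ for all $t$. By continuity the difference has a fixed sign. For $|t'-t|\le T$, the derivatives of $\vp_{t,t'}$ of orders $1$ to $6$ are uniformly bounded on $\vp_t(\cU_0)$. Differentiating \eqref{conj} in $I$ and multiplying by $(\na X^{t'})^{-1}$, we see inductively that $R_{t'}-R_t$ is bounded in $C^6$.

Let $R(I,t)$ equal $R_{nT}(I)$ at the times $t=nT$, and be affine in $t$ between them. Set
\[
X(\theta,I,t)=Y(\theta-R(I,t),I,t),\qquad \rho=\del_tR .
\]
This is an adapted chart. For $nT\le t\le(n+1)T$ it equals $\vp_{nT,t}\circ X^{nT}(\theta-R+R_{nT},I)$, which gives the bounds on $X$. On the same interval $\rho=(R_{(n+1)T}-R_{nT})/T$. So $\rho$ is bounded in $C^6$ and $\pm\del_I\rho(0,t)\ge1/T$. We obtain \eqref{rho} by decreasing $\delta$.
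\end{proof}

\subsection{Bounds for a twisting transport operator}

Let $\sigma\in\{\frac12,\frac32,\dots\}$, and let $\delta_hf=f(\theta+h,I,t)-f(\theta,I,t)$. We denote by $\cC^\sigma$ the Banach space of measurable functions with finite norm
\[
\norm f_\sigma=\operatorname*{ess\,sup}_{t\in\R}\Big(\norm{f(t)}_{C^\sigma}+\sup_{h\ne0}|h|^{-1/2}\norm{\delta_hf(t)}_{C^\sigma}\Big).
\]
Here $C^\sigma$ is the H\"older space on $\T\times\R$ or on $\T^2$. The extra half derivative in $\theta$ will allow us to sum over tangential frequencies without a logarithmic loss.

The space $\cC^\sigma$ is an algebra, and by interpolation
\begin{equation}\label{embed}
\norm f_\sigma\le C\sup_t\norm{f(t)}_{C^{\sigma+1/2}} .
\end{equation}
A bounded operator between H\"older spaces which commutes with translations in $\theta$ is bounded between the corresponding spaces $\cC^\sigma$.

\begin{lem}\label{hardy}
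Let $D=\del_t+\rho(I,t)\del_\theta$, with $\rho$ as in \eqref{rho}. If $f\in\cC^{1/2}$ vanishes for $|I|\ge3\delta/4$ and $Df\in\cC^{9/2}$, then
\[
\norm{\del_\theta f}_{7/2}\le C\norm{Df}_{9/2}.
\]
\end{lem}

\begin{proof}
Reflecting $\theta$ if necessary, we assume that $\del_I\rho\ge c$. We work on $\T\times\R$, with dual variables $(j,\eta)$.

\emph{Step 1: frequency decomposition.} Let $\psi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $\mu\ge1$ put $p_\mu(j)=\psi(j/\mu)-\psi(2j/\mu)$. A \emph{block} $\Pi$ with dyadic parameters $1\le\mu\le\lambda$ is a Fourier multiplier with symbol
\[
q=p_\mu(j)\psi(\eta/\mu)\quad\text{if }\lambda=\mu,\qquad
q=p_\mu(j)p_\lambda(\eta)1_{\{\pm j\eta>0\}}\quad\text{if }\lambda>\mu .
\]
The blocks are uniformly bounded on $L^\infty$. For fixed $\mu$ they have spectrum in $|(j,\eta)|\approx\lambda$, and they sum to the multiplier $P_\mu$ with symbol $p_\mu(j)$. If $g$ has zero mean in $\theta$, then
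\begin{equation}\label{LP}
\norm g_\sigma\le C\sup_{t,\Pi}\ \mu^{1/2}\lambda^\sigma\norm{\Pi g(t)}_{L^\infty}.
\end{equation}
Indeed, suppose the supremum is $1$. The Littlewood--Paley description of $C^\sigma$ \cite[Chapter 2]{bcd} gives $\norm{P_\mu g}_{C^\sigma}\le C\mu^{-1/2}$. Bernstein's inequality gives $\norm{\delta_hP_\mu g}_{C^\sigma}\le C\mu^{-1/2}\min(1,\mu|h|)$. Summing over $\mu$ yields \eqref{LP}.

Let $\tilde P_\mu$ have symbol $\tilde p(j/\mu)$, where $\tilde p\in C^\infty_c(\R\setminus0)$ equals $1$ on the support of $p_1$. Its kernel has mean zero and is concentrated at scale $1/\mu$, so
\begin{equation}\label{LP2}
\mu^\sigma\norm{\tilde P_\mu g(t)}_{L^\infty}\le C\norm{\tilde P_\mu g(t)}_{C^\sigma}\le C\mu^{-1/2}\norm g_\sigma .
\end{equation}

\emph{Step 2: decay in one direction of time.} Fix $t$, and put
\[
b(I)=\int_t^{t+\tau}\rho(I,t')\,dt',\qquad (\cT_\tau g)(\theta,I)=g(\theta+b(I),I).
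\]
For $|I|\le\delta$ and $\tau\ne0$ we have $b'/\tau\ge c$, and $|b^{(l)}|\le C|\tau|$ for $l\le6$. For a block with $\lambda>\mu$ and $j\eta>0$ we consider only $\tau\le0$. For every other block we consider only $\tau\ge0$. Let $\Lambda=\lambda+\mu|\tau|$. We claim that for $\sigma\le9/2$, and $g\in\cC^\sigma$ vanishing for $|I|\ge3\delta/4$,
\begin{equation}\label{decay}
\norm{\Pi\,\cT_\tau\, g(t+\tau)}_{L^\infty}\le C\mu^{-1/2}\Lambda^{-\sigma}\norm g_\sigma .
\end{equation}
Since $\Pi\cT_\tau=\Pi\cT_\tau\tilde P_\mu$, this follows from \eqref{LP2} if $\lambda=\mu$ and $\tau\le8/c$. In all other cases our choice of the sign of $\tau$ gives
\begin{equation}\label{phase}
|jb'(I)-\eta|\ge c'\Lambda\qquad\text{for }(j,\eta)\in\operatorname{supp}q,\quad|I|\le\delta .
\end{equation}

Let $G(\theta,I)$ be a $C^5$ function supported in $|I|<\delta$. Then
\[
\Pi\cT_\tau G(\theta_0,I_0)=\frac1{4\pi^2}\sum_j\int q(j,\eta)\iint Ge^{i\Psi}\,d\theta\,dI\,d\eta,\qquad
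\Psi=j(\theta_0-\theta+b(I))+\eta(I_0-I).
\]
We have $\del_I\Psi=jb'-\eta$. Five integrations by parts in $I$ turn this expression into
\[
\sum_{k=0}^5\iint K_k\,\del_I^kG\,d\theta\,dI,\qquad K_k=\sum_j\int q\,c_k\,e^{i\Psi}\,d\eta .
\]
Each $c_k(I,j,\eta)$ is a linear combination of products
\[
(jb'-\eta)^{-5-n}\prod_{\nu=1}^njb^{(l_\nu)},\qquad n\ge0,\quad 2\le l_\nu\le6 .
\]
By \eqref{phase}, $qc_k=O(\Lambda^{-5})$ uniformly in $I$. This remains true after any fixed number of applications of $\mu\del_j$ and $\lambda\del_\eta$. The support of $q$ has size $O(\mu)\times O(\lambda)$. Poisson summation in $j$, followed by two integrations by parts in each of $j$ and $\eta$, gives
\[
\int_\T|K_k|\,d\theta\le C\Lambda^{-5}\lambda\,(1+\lambda|I-I_0|)^{-2}.
\]
Thus $\norm{\Pi\cT_\tau G}_{L^\infty}\le C\Lambda^{-5}\norm G_{C^5}$. We also have $\norm{\Pi\cT_\tau G}_{L^\infty}\le C\norm G_{L^\infty}$.

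Now take $G=\tilde P_\mu g(t+\tau)$. Let $G'$ be its mollification at scale $\delta/(8\Lambda)$, using a kernel supported in the unit ball whose moments of orders $1$ to $4$ vanish. Then $G'$ is supported in $|I|<\delta$, and
\[
\norm{G-G'}_{L^\infty}+\Lambda^{-5}\norm{G'}_{C^5}\le C\Lambda^{-\sigma}\norm G_{C^\sigma}.
\]
With \eqref{LP2}, this proves \eqref{decay}.

\emph{Step 3: integration from infinity.} After a modification on a null set of times, integration along the characteristics of $D$ gives
\[
f(t)=\cT_{\tau_1}f(t+\tau_1)-\int_0^{\tau_1}\cT_\tau(Df)(t+\tau)\,d\tau .
\]
Apply a block $\Pi$, and let $\tau_1$ tend to infinity in the direction chosen for that block. The first term tends to zero by \eqref{decay} with $\sigma=1/2$. Using Bernstein's inequality and \eqref{decay} with $\sigma=9/2$, we find
\[
\norm{\Pi\del_\theta f(t)}_{L^\infty}\le C\mu^{1/2}\norm{Df}_{9/2}\int_0^\infty\frac{d\tau}{(\lambda+\mu\tau)^{9/2}}\le C\mu^{-1/2}\lambda^{-7/2}\norm{Df}_{9/2}.
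\]
The lemma follows from \eqref{LP}.
\end{proof}

The operator $\cD$ couples the components of $\dot\Ga$, and the coupling is too strong to be treated as an error in Lemma \ref{hardy}. We remove it by showing that, up to smoother terms, $\dot\Ga$ consists of the third derivatives of one scalar function.

\begin{lem}\label{tensor}
Let $\rho$ satisfy \eqref{rho}. Let $\dot\Ga$ be supported in $|I|\le\delta/2$, with $\dot\Ga^k_{ij}=\dot\Ga^k_{ji}$ and $\dot\Ga^k_{kj}=0$. Then
\[
\norm{\del_\theta\dot\Ga}_{1/2}\le C\cN,\qquad \cN=\norm{\dot\Ga}_{1/2}+\norm{\curl\dot\Ga}_{1/2}+\norm{\cD\dot\Ga}_{3/2}.
\]
\end{lem}

\begin{proof}
Extend $\rho$ to a $2\pi$-periodic function of $I$, bounded in $C^6$, and work on $\T^2$. Write $\rho'=\del_I\rho$. The components of $\dot\Ga$ are
\[
A_0=-\dot\Ga^I_{\theta\theta},\qquad A_1=\dot\Ga^\theta_{\theta\theta}=-\dot\Ga^I_{\theta I},\qquad A_2=\dot\Ga^\theta_{\theta I}=-\dot\Ga^I_{II},\qquad A_3=\dot\Ga^\theta_{II}.
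\]
By the definitions of $\curl$ and $\cD$, the functions
\[
Q_m=\del_IA_m-\del_\theta A_{m+1}\quad(0\le m\le2),\qquad G_m=DA_m+m\rho'A_{m-1}\quad(0\le m\le3)
\]
are, up to sign, components of $\curl\dot\Ga$ and of $\cD\dot\Ga$.

Put $\del^{(m)}=\del_\theta^{3-m}\del_I^m$ and $c_m=\binom3m$, so that $\sum c_m\del^{(m)}\del^{(m)}=\Delta^3$. Let $\Delta^{-3}$ invert $\Delta^3$ on functions of mean zero and vanish on constants. It maps $\cC^\sigma$ to $\cC^{\sigma+6}$. Define
\[
H=\Delta^{-3}\sum_mc_m\del^{(m)}A_m,\qquad r_m=A_m-\del^{(m)}H .
\]
Then $\norm H_{7/2}\le C\cN$ and $\sum c_m\del^{(m)}r_m=0$. Moreover
\[
\Delta^3r_n=\sum_mc_m\del^{(m)}\big(\del^{(m)}A_n-\del^{(n)}A_m\big).
\]
For $m>n$ the expression in parentheses equals $\sum_{l=n}^{m-1}\del_\theta^{3-m-n+l}\del_I^{m+n-1-l}Q_l$, which involves only second derivatives of the $Q_l$. The case $m<n$ is symmetric. Since $r_n$ has the same mean as $A_n$, we obtain $\norm{r_n}_{3/2}\le C\cN$.

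Next we estimate $DH$. The Leibniz rule gives
\[
\del^{(m)}DH=D\del^{(m)}H+m\rho'\del^{(m-1)}H+E_m,\qquad E_m=\sum_{k=2}^m\binom mk\rho^{(k)}\del_\theta^{4-m}\del_I^{m-k}H .
\]
At most two derivatives fall on $H$ in $E_m$, so $\norm{E_m}_{3/2}\le C\cN$. Substituting $\del^{(m)}H=A_m-r_m$, we get
\[
\del^{(m)}DH=G_m+E_m-m\rho'r_{m-1}-Dr_m .
\]
Apply $c_m\del^{(m)}$, sum over $m$, and use $\sum c_m\del^{(m)}r_m=0$. The time derivatives of the $r_m$ drop out, and we are left with
\[
\Delta^3DH=\sum_mc_m\del^{(m)}\big(G_m+E_m-m\rho'r_{m-1}\big)-\sum_mc_m\big[\del^{(m)},\rho\del_\theta\big]r_m .
\]
The commutator is
\[
\big[\del^{(m)},\rho\del_\theta\big]r=\sum_{k=1}^m(-1)^{k+1}\binom mk\del_\theta^{4-m}\del_I^{m-k}\big(\rho^{(k)}r\big).
\]
So $\Delta^3DH$ is a sum of derivatives of order at most three of functions whose $\cC^{3/2}$ norms are at most $C\cN$. As $DH$ has mean zero, it follows that $\norm{DH}_{9/2}\le C\cN$.

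Let $\chi_1(I)$ be a smooth cutoff, equal to $1$ near $|I|\le\delta/2$ and supported in $|I|<3\delta/4$. It commutes with $D$, so Lemma \ref{hardy} gives $\norm{\del_\theta(\chi_1H)}_{7/2}\le C\cN$. Near the support of $A_m$ we have $\del_\theta A_m=\del^{(m)}\del_\theta(\chi_1H)+\del_\theta r_m$. This proves the lemma.
\end{proof}

\subsection{Proofs of the main bound and of the analyticity of level curves}

Fix the chart of Lemma \ref{goodchart}. All functions in the following spaces are supported in $|I|\le\delta/2$. Let $B$ consist of the triples $V=(\dot M,\dot\Ga,\dot L)$ with $\dot\Ga^k_{ij}=\dot\Ga^k_{ji}$ and $\dot\Ga^k_{kj}=0$ for which
\[
\norm V_B=\norm{\dot M}_{3/2}+\norm{\dot L}_{5/2}+\norm{\dot\Ga}_{1/2}+\norm{\del_\theta\dot\Ga}_{1/2}+\norm{\curl\dot\Ga}_{1/2}+\norm{\cD\dot\Ga}_{3/2}
\]
is finite. Derivatives are taken in the sense of distributions, so $B$ is complete. Let
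\[
B_-=\cC^{1/2}\times\cC^{1/2}\times\cC^{3/2},\qquad E=\cC^{1/2}\times\cC^{1/2}\times\cC^{1/2}\times\cC^{3/2}.
\]
By the algebra property and \eqref{embed}, $\Phi:B\to E$ is a continuous polynomial. The map \eqref{Z} is bounded from $B$ to $B_-$.

\begin{prop}\label{bound2}
The estimate \eqref{crit2} holds in these spaces.
\end{prop}

\begin{proof}
Put $\cN=\norm{\Phi'(0)V}_E+\norm V_{B_-}$. We use the four relations \eqref{lin} in order. Those for $\Phi_1$ and $\Phi_2$ give
\[
\norm{\dot M}_{3/2}+\norm{\curl\dot\Ga}_{1/2}\le C\cN .
\]
The one for $\Phi_3$ then gives $\norm{\mathsf g^{ij}\del_i\del_j\dot L}_{1/2}\le C\cN$. The matrix $\mathsf g$ is uniformly elliptic and bounded in $C^5$. So the interior Schauder estimate \cite[Chapter 6]{gt},
\[
\norm f_{C^{5/2}}\le C\big(\norm{\mathsf g^{ij}\del_i\del_jf}_{C^{1/2}}+\norm f_{L^\infty}\big),
\]
holds uniformly in $t$ for $f$ supported in $|I|\le\delta/2$. Apply it first to $\dot L$. Then apply it to $\delta_h\dot L$, using
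\[
\mathsf g^{ij}\del_i\del_j\delta_h\dot L=\delta_h(\mathsf g^{ij}\del_i\del_j\dot L)-(\delta_h\mathsf g^{ij})\,\del_i\del_j\dot L(\theta+h,I,t).
\]
This gives $\norm{\dot L}_{5/2}\le C\cN$. The relation for $\Phi_4$ now gives $\norm{\cD\dot\Ga}_{3/2}\le C\cN$. Lemma \ref{tensor} bounds the remaining term $\norm{\del_\theta\dot\Ga}_{1/2}$.
\end{proof}

\begin{theo}\label{main2}
Suppose that Assumption \ref{bounded} and the twisting condition \eqref{twist} hold. Then the level curves of $\om(\cdot,t)$ near $\ga_t$ have parametrizations $\theta\mapsto X(\theta,I,t)$, $|I|\le\delta/4$, with $I=0$ corresponding to $\ga_t$, such that
\[
|\del_\theta X|\ge C^{-1},\qquad |\del_\theta^kX|+\big|\del_\theta^k\big(u(X,t)\big)\big|\le C^kk!\qquad\text{for all }k\ge1 .
\]
The constant $C$ is independent of $\theta$, $I$ and $t\in\R$. In particular, each $\ga_t$ is a real analytic curve, and the velocity is analytic along it.
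\end{theo}

\begin{proof}
We check that the curve \eqref{Ws} is $C^1$ in $B$. As functions of $(s,\theta,I)$ with $|s|\le1$, and uniformly in $t$, $M_s$ is bounded in $C^5$, $\Ga_s$ in $C^4$, and $L_s$ in $C^6$. By \eqref{E4}, $\cD\Ga_s$ is bounded in $C^4$. By \eqref{embed}, the norm of $B$ is controlled by the $C^2$ norms of $\dot M$, $\dot\Ga$, $\cD\dot\Ga$ and the $C^3$ norm of $\dot L$. Thus $W_s$, $\del_sW_s$ and $\del_s^2W_s$ are bounded in $B$, and Taylor's formula shows that the curve is $C^1$.

Criterion \eqref{crit1} was verified in Section 2.2, and \eqref{crit2} is Proposition \ref{bound2}. Theorem \ref{abstract} therefore gives $|\del_\theta^kM|+|\del_\theta^kL|\le C^kk!$ for $|I|\le\delta/4$ and $k\ge1$. Since $\del_\theta X=M_\theta$ and $\del_\theta(u(X,t))=LM_\theta$, the upper bounds follow. The lower bound holds because $M$ is bounded and $\det M=1$.
\end{proof}

\begin{rem}
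One cannot expect analyticity across the level curves. Every smooth radial vorticity is a steady solution, and it twists wherever its angular velocity has nonzero derivative.
\end{rem}

\subsection{Recurrent flows, long time limits, and flows near a steady state}

In this subsection $\Omega$ is a flat torus, or a smooth bounded planar domain with $u$ tangent to the boundary.

\begin{cor}\label{cors}
(i) Let $u$ be a solution with $\sup_t\norm{u(t)}_{C^8}<\infty$ which is almost periodic in $t$ with values in $L^2$. This includes periodic and quasi-periodic solutions. For each regular level curve the mean shear $\bar S=\lim_{T\to\infty}T^{-1}\int_0^TS$ exists. If $\bar S\ne0$, the curve is analytic for all $t$.

(ii) Let $u$ be a solution for $t\ge0$ with $\sup_{t\ge0}\norm{u(t)}_{C^9}<\infty$. Let $\ga_t$ be a regular level curve for which \eqref{twist} holds with the infimum taken over $t\ge0$. Then every Hausdorff limit of curves $\ga_{t_n}$ with $t_n\to\infty$ is an analytic curve.

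(iii) Let $u_*$ be a $C^8$ steady solution, and let $\ga_*$ be a regular level curve with nonzero shear. There is a neighborhood $\mathcal V$ of $\ga_*$, and for every $K$ there is $\eps>0$, with the following property. If a solution satisfies $\norm{u(t)-u_*}_{L^2}\le\eps$ and $\norm{u(t)}_{C^8}\le K$ for all $t\in\R$, then all level curves of $\om(\cdot,t)$ which meet $\mathcal V$ are analytic.
\end{cor}

\begin{proof}
We begin with an observation. The annulus $\mathcal A_t=X^t(\T\times(-\delta,\delta))$ of Lemma \ref{coords} contains a neighborhood of $\ga_t$ of fixed width. Let $\tilde u$ be close to $u(t)$ in $C^2$, with vorticity $\tilde\om$. Then $\tilde\om\circ X^t$ is close to $w(I)$ in $C^1$. So $\{\tilde\om=w(0)\}\cap\mathcal A_t$ is a single curve, given by a graph over $\theta$ which is small in $C^1$. By \eqref{shear}, its shear is close to $S(t)$. All of this is uniform in $t$. Also, under a $C^8$ bound, closeness in $L^2$ implies closeness in $C^2$.

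(i) We use Bochner's criterion: a continuous function is almost periodic if and only if every sequence of its translates has a uniformly Cauchy subsequence. Given $t_n$, pass to a subsequence along which $u(\cdot+t_n)$ is uniformly Cauchy in $C^2$ and the points $X^{t_n}(0,0)$ converge. Let $n$ and $m$ be large. By the observation, whenever $\ga_{t+t_n}$ meets $\mathcal A_{t+t_m}$, it is a small graph over $\ga_{t+t_m}$. The set of times $t$ at which this happens is therefore open and closed, and it contains $0$. So it is all of $\R$, and $S(\cdot+t_n)$ is uniformly Cauchy. Thus $S$ is almost periodic, and $T^{-1}\int_t^{t+T}S\to\bar S$ uniformly in $t$. If $\bar S\ne0$, Lemma \ref{coords}(iii) gives \eqref{twist}, and Theorem \ref{main2} applies.

(ii) The solution is Lipschitz in time with values in $L^2$. Along a subsequence, $u(\cdot+t_n)$ therefore converges in $C^8$, locally uniformly in time, to a solution which is bounded in $C^8$ for all $t\in\R$. The flow maps and their gradients converge as well. The proof of Lemma \ref{coords} applies for $t\ge0$. It shows that the limit of $\ga_{t_n}$ is a regular level curve of the limit solution, lying in the interior of $\Omega$. Condition \eqref{twist} passes to the limit, now with $t\in\R$. We apply Theorem \ref{main2}.

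(iii) Apply the observation to $\ga_*$ and the neighboring level curves of $u_*$. For small $\eps$, each nearby level of $\om(\cdot,t)$ consists of one graph in a fixed annulus, depending continuously on $t$. A particle on this graph cannot leave it, because $\om$ is transported. The shear of the graph stays close to that of $\ga_*$. So \eqref{twist} holds by Lemma \ref{coords}(iii), and Theorem \ref{main2} applies.
\end{proof}

\begin{rem}
If $u$ and $\ga_t$ have period $T$, then $\vp_T$ takes the form $(\theta,I)\mapsto(\theta+r(I),I)$ in the chart $X^0$, and $\bar S=r'(0)/T$. For a steady flow, $S$ is the derivative in $I$ of the angular frequency of the particles. If $u_*$ is Lyapunov stable, part (iii) says that \emph{every} sufficiently small perturbation with a non-analytic level curve meeting $\mathcal V$ leaves the ball of radius $K$ in $C^8$, in the future or in the past.
\end{rem}

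\section{Analyticity of Bernoulli tori in three dimensions}

Let $u$ be a $C^\infty$ steady solution of \eqref{euler} in an open subset of $\R^3$ or of a flat three-torus. With $\om=\curl u$ and the Bernoulli function $\mathcal B=p+|u|^2/2$, the equations read
\[
u\times\om=\na\mathcal B,\qquad\na\cdot u=0 .
\]
These are also the equations of a magnetohydrostatic equilibrium, with magnetic field $u$ and plasma pressure $-\mathcal B$. Let $\Sigma$ be a compact connected component of a level set of $\mathcal B$, on which $\na\mathcal B\ne0$. The result of this section, Theorem \ref{main3}, may be summarized as follows.

\begin{theonn}
If the winding number of the streamlines has nonzero derivative across $\Sigma$, then $\Sigma$ is a real analytic surface.
\end{theonn}

\subsection{The Lagrangian setting}

We use Arnold's theorem \cite[Chapter II, \S1]{ak}. It states that a neighborhood of $\Sigma$ has smooth coordinates $(\theta,I)\in\T^2\times[-\delta,\delta]$, with $\Sigma=\{I=0\}$, in which
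\[
u=\rho(I)\cdot\na_\theta,\qquad \om=\beta(I)\cdot\na_\theta .
\]
The two fields are independent and divergence free, so the density of volume depends only on $I$. After a change of the variable $I$ we may take the Jacobian to be $1$. We then have a time-independent adapted chart $X$, and $D=\rho(I)\cdot\na_\theta$.

The winding number is the ratio $\rho^1:\rho^2$. We say that $\Sigma$ is \emph{twisting} if its derivative is nonzero, that is, if $\det(\rho(0),\rho'(0))\ne0$. In plasma physics this is called nonzero magnetic shear. After decreasing $\delta$, it gives
\begin{equation}\label{twist3}
|\rho(I)\cdot j|^2+|\rho'(I)\cdot j|^2\ge c^2|j|^2\qquad\text{for }j\in\R^2,\ |I|\le\delta .
\end{equation}

In this section $\norm\cdot$ is the $L^2$ norm. We write $\na^nf$ for the full tensor of derivatives of order $n$, so that $\norm{\na^nf}$ corresponds to the Fourier weight $|(j,\eta)|^n$. Constants written $C$ are independent of $n$. Constants written $C_n$ may depend on $n$.

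\subsection{A transport bound with a small constant}

\begin{lem}\label{hardy3}
If \eqref{twist3} holds, then for all $n\ge2$ and $f\in C_c^\infty(\T^2\times(-\delta,\delta))$,
\[
\norm{\na^n\na_\theta f}\le Cn^{-1/2}\norm{\na^{n+1}Df}+C_n\norm f_{H^n}.
\]
\end{lem}

\begin{proof}
Let $f_j(I)$ be a Fourier coefficient of $f$ in $\theta$, with $j\ne0$. Put $m=\rho\cdot j/|j|$ and $g=mf_j$, so that $(Df)_j=i|j|g$. The derivatives of $m$ are bounded uniformly in $j$, and $m^2+m'^2\ge c^2$. For $0\le k\le n$ let
\[
\phi=f_j^{(k)},\qquad e_k=\norm{g^{(k)}}+\sum_{l<k}\norm{f_j^{(l)}} .
\]
The Leibniz rule gives
\[
\norm{m\phi}\le C_ke_k,\qquad \norm{m\phi'+(k+1)m'\phi}\le\norm{g^{(k+1)}}+C_ke_k .
\]
An integration by parts gives
\[
\operatorname{Re}\int\big(m\phi'+(k+1)m'\phi\big)m'\bar\phi\,dI=\big(k+\tfrac12\big)\norm{m'\phi}^2-\tfrac12\int mm''|\phi|^2\,dI .
\]
The last integral is at most $C\norm{m\phi}\norm\phi$ in absolute value. Hence
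\[
c^2\norm\phi^2\le\norm{m\phi}^2+\norm{m'\phi}^2\le\Big(\frac C{k+1}\norm{g^{(k+1)}}+C_ke_k\Big)\norm\phi .
\]
Divide by $\norm\phi$, square, multiply by $\binom nk|j|^{2(n-k+1)}$, and sum over $k$ and $j$. Since
\[
\frac1{(k+1)^2}\binom nk\le\frac1{n+1}\binom{n+1}{k+1},
\]
Parseval's identity yields
\[
\norm{\na^n\na_\theta f}\le Cn^{-1/2}\norm{\na^{n+1}Df}+C_n\big(\norm{Df}_{H^n}+\norm f_{H^n}\big).
\]
Finally, $C_n\norm{Df}_{H^n}\le n^{-1/2}\norm{\na^{n+1}Df}+C_n'\norm{Df}$ by interpolation, and $\norm{Df}\le C\norm f_{H^1}$.
\end{proof}

\subsection{Proofs of the main bound and of the analyticity of the tori}

Let $n\ge2$, so that $H^n$ is an algebra. Consider smooth triples $V=(\dot M,\dot\Ga,\dot L)$ supported in $|I|\le\delta/2$, with $\dot\Ga^k_{ij}=\dot\Ga^k_{ji}$ and $\dot\Ga^k_{kj}=0$. Let $B$ be their closure in the norm
\[
\norm V_B=\norm{\dot M}_{H^{n+1}}+\norm{\dot L}_{H^{n+2}}+\norm{\dot\Ga}_{H^n}+\norm{\na_\theta\dot\Ga}_{H^n}+\norm{\curl\dot\Ga}_{H^n}+\norm{\cD\dot\Ga}_{H^{n+1}} .
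\]
Let $B_-=H^n\times H^n\times H^{n+1}$ and $E=H^n\times H^n\times H^n\times H^{n+1}$. In \eqref{F} the symbols $\Ga$ are differentiated only in $\theta$. So $\Phi:B\to E$ is a continuous polynomial. The map $Z:B\to B_-$ is bounded, and the curve \eqref{Ws} is smooth in $B$.

\begin{prop}\label{bound3}
If $\Sigma$ is twisting and $n$ is sufficiently large, then \eqref{crit2} holds in these spaces.
\end{prop}

\begin{proof}
It suffices to consider smooth $V$. Put
\[
\cN=\norm{\Phi'(0)V}_E+\norm V_{B_-},\qquad \Theta=\norm{\na^n\na_\theta\dot\Ga}.
\]
We will use repeatedly that, for a smooth coefficient $h$,
\begin{equation}\label{leib}
\norm{\na^n(hf)-h\na^nf}\le C_n\norm f_{H^{n-1}} .
\end{equation}
This keeps the constants in the leading terms independent of $n$.

The relations \eqref{lin} for $\Phi_1$ and $\Phi_2$ give $\norm{\dot M}_{H^{n+1}}+\norm{\curl\dot\Ga}_{H^n}\le C_n\cN$. Apply the interior elliptic estimate $\norm{\na^2f}\le C(\norm{\mathsf g^{ij}\del_i\del_jf}+\norm f)$ to each component of $\na^n\dot L$, and sum the squares. The relation for $\Phi_3$, and then the one for $\Phi_4$, give
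\begin{equation}\label{LG}
\norm{\na^{n+2}\dot L}\le C\Theta+C_n\cN,\qquad \norm{\na^{n+1}\cD\dot\Ga}\le C\Theta+C_n\cN .
\end{equation}

We next compare $\cD\dot\Ga$ with $D\dot\Ga$. The field $v$ is tangential and depends only on $I$. So the difference involves only two kinds of components: $\dot\Ga^k_{pj}$ with $p$ tangential, and $\dot\Ga^I_{ij}$. Every first derivative of these is a combination of components of $\na_\theta\dot\Ga$ and $\curl\dot\Ga$. For the first kind this follows from
\[
\del_l\dot\Ga^k_{pj}=\del_p\dot\Ga^k_{lj}+(\curl\dot\Ga)^k_{lpj}.
\]
For the second kind only $\del_I\dot\Ga^I_{ij}$ needs attention. The condition $\dot\Ga^k_{kj}=0$ gives $\del_k\dot\Ga^k_{ij}=(\curl\dot\Ga)^k_{kij}$, which expresses it in the required form. Together with \eqref{leib} and \eqref{LG}, this shows that
\[
\norm{\na^{n+1}D\dot\Ga}\le C\Theta+C_n\cN .
\]

Lemma \ref{hardy3}, applied to each component of $\dot\Ga$, now gives $\Theta\le Cn^{-1/2}\Theta+C_n\cN$. Choose $n$ so that $Cn^{-1/2}\le1/2$. Then $\Theta\le C_n\cN$, and \eqref{LG} bounds the remaining terms of $\norm V_B$.
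\end{proof}

\begin{theo}\label{main3}
Let $\Sigma$ be a twisting regular Bernoulli torus of a $C^\infty$ steady Euler flow. Then, for all $I$ near $0$, the embeddings $X(\cdot,I)$ of $\T^2$ are real analytic, uniformly in $I$. In particular, $\Sigma$ and the neighboring Bernoulli tori are real analytic surfaces, the restrictions of $u$ and $\om$ to them are analytic, and the vortex lines on them are analytic curves.
\end{theo}

\begin{proof}
By Proposition \ref{bound3}, Theorem \ref{abstract} applies for each of the two choices of $\zeta$. It gives $|\del_{\theta_1}^kM|+|\del_{\theta_2}^kM|\le C^kk!$ for $|I|\le\delta/4$ and $k\ge1$. So the Fourier coefficients of $M$ in $\theta$ decay exponentially, uniformly in $I$, and $X(\cdot,I)$ is analytic. The remaining statements follow from $u(X)=Mv$ and $\om(X)=M\beta$.
\end{proof}

\section{Counterexamples in the absence of twisting}

The solutions in this section are classical. We record them to show that analytic particle paths alone do not yield our conclusions.

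\subsection{Parallel flows in three dimensions}

Let $\ga$ be a smooth, nowhere analytic, simple closed curve bounding a disc in $\T^2$. Choose a smooth function $q$ with $q=1$ and $\na q\ne0$ on $\ga$. Then $u=(0,0,q(x_1,x_2))$ is a steady solution on $\T^3$, with $p=0$ and $\mathcal B=q^2/2$. The surface $\ga\times\T$ is a regular Bernoulli torus, and it is nowhere analytic. The particles move along vertical lines at constant speed, so the winding number is constant. Thus the twisting hypothesis cannot be removed from Theorem \ref{main3}.

\subsection{Ptolemaic vortices in two dimensions}

The vortices of Abrashkin and Yakubovich \cite{ay} depend on an arbitrary holomorphic function. We take
\[
h(\xi)=\frac14\sum_{k\ge1}2^{-k^2}\xi^{2^k}.
\]
This function is smooth on the closed unit disc, where $|h'|\le1/2$. By Hadamard's gap theorem, the unit circle is its natural boundary. Identify $\R^2$ with $\C$, and define
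\[
F_t(\xi)=\begin{cases}\xi+h(e^{it}\bar\xi),&|\xi|\le1,\\ \xi+h(e^{it}/\xi),&|\xi|\ge1,\end{cases}
\qquad
u(F_t(\xi),t)=\begin{cases}i\xi,&|\xi|\le1,\\ i/\bar\xi,&|\xi|\ge1.\end{cases}
\]
The map $F_t-\mathrm{Id}$ has Lipschitz constant at most $1/2$. So $F_t$ is a bi-Lipschitz map of the plane, and $u$ is a Lipschitz field which is $2\pi$-periodic in time and decays at infinity.

Outside the curve $\ga_t=F_t(\{|\xi|=1\})$ the function $\bar u$ is holomorphic, so $u$ is divergence free and irrotational there. Inside, the identity $2\del_zu=\na\cdot u+i\om$ gives
\[
\na\cdot u=0,\qquad \om=\frac2{1-|h'(e^{it}\bar\xi)|^2}.
\]
The particle paths inside are $t\mapsto F_t(e^{it}\xi_0)=e^{it}\xi_0+h(\bar\xi_0)$, and $\om$ is constant along them. Hence $u$ is a time-periodic solution of \eqref{euler} with bounded vorticity.

For $0<c<2$, the boundary of $\{\om>c\}$ is the smooth curve $\ga_t$. If an arc of it were analytic, Schwarz reflection would continue the exterior conformal map $F_t$ across an arc of the unit circle. This contradicts the choice of $h$. So $\ga_t$ is nowhere analytic, although each of its particles moves on a circle.

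All particles in the vortex have the same period, so there is no twisting inside it. The vorticity also jumps across $\ga_t$. The example therefore leaves open whether a non-twisting regular level curve can fail to be analytic under Assumption \ref{bounded}.

\end{document}
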